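\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\KK{\mathbb{K}}
\def\T{\mathcal{T}}
\def\AJ{\mathrm{AJ}}
\def\Alb{\mathrm{Alb}}
\def\td{\operatorname{trdeg}}
\def\dra{\dashrightarrow}
\def\ol{\overline}

\begin{document}

\title[Rational curves and the Abel--Jacobi map]{Quotients of Spaces of Rational Curves and the Abel--Jacobi Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex Fano manifold on which the rational curves through any point exceed their expected dimension by at most one. Let $M$ be a family of free rational curves of large degree which does not come from a cover of $X$. We prove that every dominant rational map from $M$ to a non-uniruled variety of bounded dimension factors through the Abel--Jacobi map. Hence the maximal rationally connected quotient of $M$ is either the intermediate Jacobian or has dimension tending to infinity with the degree. A version for maps dominated by combs holds on every rationally connected variety.
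\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}

Let $X$ be a smooth projective rationally connected variety over $\CC$, of dimension $n\geq2$. By a \emph{family} we mean an irreducible component of the moduli space of non-constant free rational curves on $X$. Let $J$ be the intermediate Jacobian of $1$-cycles. It is an abelian variety with $H_1(J,\ZZ)=H_3(X,\ZZ)/\text{torsion}$. Each family $M$ has an Abel--Jacobi map $\AJ:M\to J$, defined up to translation. This map factors through the maximal rationally connected (MRC) quotient of $M$, which is not uniruled \cite{GHS}.

Castravet \cite{C} raised the problem of finding these quotients. For the moduli space of stable bundles of rank $2$ with fixed odd determinant on a curve, she showed that the MRC quotient of the main component is $J$ in every degree. Harris, Roth and Starr \cite{HRS1} proved that $\AJ$ is the MRC fibration for curves of degree at most $5$ on a cubic threefold. The same statement cannot hold for all $X$: a very general cubic fourfold has $J=0$, but its spaces of rational curves of odd degree at least $5$ are not uniruled \cite{dJS}.

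Our goal is to show that, in large degree, the Abel--Jacobi map nevertheless has a universal property.

A \emph{cover} is a finite surjection $Y\to X$ of degree at least $2$, with $Y$ normal and irreducible. A family is \emph{primitive} if there is no cover to which its general member lifts. Primitive families always exist, and remain primitive when further curves are glued on (Section \ref{review}). We consider the following condition.
\begin{equation*}\tag{$\star$}\label{star}
\parbox{4.7in}{For every $x\in X$ and every $\delta$, the integral rational curves of anticanonical degree $\delta$ through $x$ have at most $\delta-1$ moduli.}
\end{equation*}
The expected number is $\delta-2$. The condition holds for all Fano threefolds of Picard number one and index at least two, for general quartic threefolds, and for general Fano hypersurfaces of index at least three (Section \ref{examples}).

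\begin{thm}\label{main}
Let $X$ be a Fano manifold satisfying \eqref{star}. For every $p$ there is an integer $N$ with the following property. If $M$ is a primitive family with $M\cdot D\geq N$ for every prime divisor $D\subset X$, then:
\begin{itemize}
\item[i)] $\AJ:M\to J$ is dominant, with irreducible general fiber;
\item[ii)] every dominant rational map from $M$ to a non-uniruled variety of dimension at most $p$ factors through $\AJ$.
\end{itemize}
\end{thm}

In Picard number one, the numerical hypothesis just says that $M$ has large degree.

\begin{cor}\label{gap}
In the situation of Theorem \ref{main}, either $\AJ$ is the MRC fibration of $M$, or the MRC quotient of $M$ has dimension greater than $p$.
\end{cor}

Both cases occur. We do not decide between them for a given $X$, and we do not compute $N$.

The Fano condition and \eqref{star} are used only to show that a suitable locus of combs dominates the quotient. The rest of the argument is general.

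\begin{thm}\label{combs}
Let $X$ be any smooth projective rationally connected variety. Let $M_0$ be a primitive family, and let $\tau_1,\dots,\tau_r$ be families such that every prime divisor has positive intersection with one of them. For every $p$ there is an integer $k_0$ with the following property.

Let $\Lambda$ be the locus of combs with handle in $M_0$ and $k_a\geq k_0$ teeth in $\tau_a$ for each $a$, and let $M$ be the family of their smoothings. Let $\varphi:M\dra Z$ be a dominant map to a non-uniruled variety of dimension at most $p$, through which $\AJ$ factors. If $\Lambda$ dominates $Z$, then $Z\dra J$ is birational.
\end{thm}

\subsection{Main idea}

Inside a very general fiber of $\varphi$, we degenerate a curve to a comb with a bounded handle and many bounded teeth. This is a relative form of Movable Bend-and-Break \cite{BLRT}, with a dimension count in the style of \cite{HRS2}.

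On such combs $\varphi$ is a symmetric function of the teeth. Since $Z$ is small and not uniruled, $\varphi$ depends on the teeth only through a sum in an abelian variety.

Enough teeth can be reassembled into any prescribed curve, in particular into a second copy of the handle. Exchanging the two copies shows that the handle contributes nothing more. A topological argument then identifies the abelian variety with $J$.

The last two steps use grafting of rational curves. This goes back to Donaldson and Gournay \cite{Go}, and was recently developed for rationally connected varieties in \cite{DGX,HW,Be}. Lemma \ref{graft} is a variant of Beraldo's replacement theorem \cite[Proposition 1.4.3]{Be}, proved by the same method. We include a proof because we are not free to choose the grafted family. For an earlier use of Lemma \ref{extend} together with symmetry, see \cite{Lin}.

\subsection{Notations}

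All stable maps have genus $0$. The unobstructed ones form a smooth stack, which contains every stable map whose non-constant components are free. For a family $\tau$, let $\ol\tau$ be the component of this stack containing $\tau$.

We write $\tau_x$ for the space of members of $\tau$ with a marked point mapping to $x$. We define $\ol\tau_x$ similarly, requiring that evaluation at the marked point be smooth. For $f:\PP^1\to X$ we put
\[
U(f,\tau)=\{(z,g)\mid z\in\PP^1,\ g\in\tau_{f(z)}\}.
\]

A \emph{comb} is a free curve, the handle, with free curves attached at distinct points. The \emph{type} of such a tooth is its family. A \emph{bouquet} $g_1\vee\dots\vee g_k$ consists of free curves, the petals, attached to a contracted $\PP^1$, which is omitted if unstable.

A map from an irreducible variety to an abelian variety \emph{generates} the smallest abelian subvariety containing the differences of its values. We use freely that such a map is regular on the smooth locus, and that on a product it is a sum of maps from the factors.

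\section{Review of free curves and gluing}\label{review}

We use the standard facts of \cite[II.3, IV.3]{K}. Evaluation on free curves is smooth. A general member of a family avoids a given subset of codimension $2$ and is transverse to a given reduced divisor. Every point of $X$ lies on a very free curve, and $X$ is simply connected.

Let $Y\to X$ be a cover. By properness, a limit of stable maps which lift to $Y$ also lifts. By transversality, a lift of a general free curve passes only through points where $Y\to X$ is \'etale. A lift with this property extends to all nearby stable maps.

\begin{lemma}\label{prim}
Let $\tau$ be a primitive family and $\tau'$ any family.
\begin{itemize}
\item[i)] For general $x$, the space $\tau_x$ is irreducible. A rational map on $X$ which is constant on the general member of $\tau$ is constant.
\item[ii)] For general $f\in\tau$, the space $U(f,\tau')$ is irreducible.
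\item[iii)] The stable maps obtained by attaching a member of $\tau$ to a member of $\ol{\tau'}$ smooth to a single family $\tau+\tau'$, which is primitive.
\end{itemize}
\end{lemma}

\begin{proof}
i) The general member lifts to the Stein factorization of the evaluation map, which therefore has degree one. If a non-constant function $h$ were constant on the general member, that member would lift to the cover defined by $h^{1/\ell}$, for a large prime $\ell$.

ii) Let $Y\to X$ be the Stein factorization for $\tau'$. Since $U(f,\tau')$ is smooth over $\PP^1$, it suffices to show that $\PP^1\times_XY$ is irreducible. If not, $f$ lifts to the variety of $j$-element subsets of the fibers of $Y$, for some $0<j<\deg Y$. No component of that variety has degree one over $X$. This contradicts primitivity.

iii) The space of such unions is smooth over the universal curve of $\ol{\tau'}$, with irreducible general fiber by i). Hence it is irreducible. If $\tau+\tau'$ lifted to a cover, so would its limits, and therefore so would $\tau$.
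\end{proof}

Smoothing one node at a time shows that a sum of families is well defined, independently of the order and the manner of gluing, as soon as one summand is primitive. By ii), a locus of combs with primitive handle and teeth of given types is irreducible.

Let $X^\sigma$ be the open set covered by the very free members of a family $\sigma$.

\begin{lemma}\label{sigma}
Let $\tau_1,\dots,\tau_r$ be as in Theorem \ref{combs}. Some bouquet with petals of these types smooths to a primitive family $\sigma$ such that $X\setminus X^\sigma$ has codimension at least $2$. There is also a primitive family $\omega$ with $X^\omega=X$.
\end{lemma}

\begin{proof}
For general $x$, form a bouquet with one general petal from each component of each $(\tau_a)_x$. These bouquets smooth to one family $\sigma_0$.

Suppose that $\sigma_0$ lifts to a cover $Y$. Then over a general $x$ there is a point $y$ through which all these petals lift. Such points $y$ form a dense constructible subset of $Y$, so for general $x$ every point over $x$ has this property. Thus a general member of $\tau_a$ has $\deg Y$ distinct lifts, all contained in the \'etale locus, and it misses the branch divisor. By hypothesis there is then no branch divisor. This contradicts purity and $\pi_1(X)=1$. So $\sigma_0$ is primitive.

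The closures of the loci swept out by $(j\sigma_0)_x$ are irreducible and increase with $j$. They stabilize to a variety $V(x)$. Gluing shows that $V(y)=V(x)$ when $x$ and $y$ are general points of a general member of $\sigma_0$. By Lemma \ref{prim} i), the map $x\mapsto V(x)$ is constant, so $V(x)=X$. Hence the general member of $\sigma=j\sigma_0$ is very free for large $j$. It meets every divisor, so $X\setminus X^\sigma$ contains no divisor.

Finally, finitely many sets $X^\tau$ cover $X$. Let $\omega$ be the sum of $\sigma$ and the corresponding families $\tau$. A very free curve through a given point can be glued to very free members of the other summands, and the union can be smoothed while keeping that point.
\end{proof}

For a non-uniruled projective variety $Z$, let $Z^\circ$ be the set of points lying on no rational curve. It contains the very general point.

\begin{lemma}\label{extend}
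Let $\varphi:S\dra Z$ be a meromorphic map from a complex manifold. If its graph contains a point $(s,z)$ with $z\in Z^\circ$, then $\varphi$ is holomorphic at $s$.
\end{lemma}

\begin{proof}
Resolve $\varphi$ near $s$ by blowing up smooth centers. The fiber over $s$ is rationally chain connected, so it maps to $z$.
\end{proof}

Given $\varphi:M\dra Z$, we say that an irreducible locally closed $\Lambda\subset\ol M$ \emph{dominates} $Z$ if the part of the graph of $\varphi$ lying over $\Lambda$ has dense image in $Z$. By Lemma \ref{extend}, this holds if and only if $\varphi$ is regular at the general point of $\Lambda$ and $\varphi|_\Lambda$ is dominant. If $\Lambda$ dominates $Z$, then so does every irreducible locus whose closure contains $\Lambda$.

\section{Symmetric maps to non-uniruled varieties}

\begin{prop}\label{sym}
Let $U_1,\dots,U_r$ be smooth irreducible varieties and let $k_a\geq2p+1$. Let $\psi:\prod U_a^{k_a}\dra Z$ be a dominant map to a non-uniruled variety of dimension $q\leq p$, invariant under permutations of the factors of each type.

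Then there are an abelian variety $A$, morphisms $\alpha_a:U_a\to A$, and a dominant generically finite map $\pi:A\dra Z$, such that
\[
\psi\big((u_{a,i})\big)=\pi\Big(\sum_{a,i}\alpha_a(u_{a,i})\Big).
\]
The sum of $p$ terms of each type already dominates $A$.
\end{prop}

\begin{proof}
We may assume that $Z$ and the $U_a$ are smooth and projective, and that $q>0$. Put $Y=\prod U_a^{k_a}$. Let $L\subset\Omega^q_Y$ be the saturation of $\psi^*K_Z$. This line bundle is invariant under the permutations, and it is pseudo-effective because $K_Z$ is \cite{BDPP}.

A non-zero K\"unneth component of $L\to\Omega_Y^q$ involves at most $q$ factors, so it omits a factor of each type. On a general fiber in such a direction, $L$ is pseudo-effective and maps non-trivially to a trivial bundle. It is therefore trivial there. By symmetry and the seesaw principle, $L$ is trivial. It is generated by a holomorphic form $\theta$, which is a sum of products of holomorphic forms on the factors.

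Let $s:Y\to\prod_a\Alb(U_a)$ be the sum map, and let $\mathfrak a$ be the Lie algebra of its target. At a general $u\in Y$ choose vectors $e_1,\dots,e_q$, each tangent to one factor, which map to a basis of $T_{\psi(u)}Z$. Let $I$ be the set of factors used. If $v$ is tangent to a factor outside $I$, the coordinates of $d\psi(v)$ in this basis are
\[
\theta(e_1,\dots,v,\dots,e_q)/\theta(e_1,\dots,e_q).
\]
These are the values on $v$ of holomorphic $1$-forms on that factor. The $1$-forms depend only on the data in the factors of $I$ and, by symmetry, on the type of the factor. Thus $d\psi=P_I\circ ds$ on the factors outside $I$, for a linear map $P_I:\mathfrak a\to T_{\psi(u)}Z$ whose matrix depends only on the data in $I$.

By symmetry there is a second such set $I'$, disjoint from $I$. The change of basis depends only on the data in $I\cup I'$. Varying a remaining factor of each type gives $P_I=P_{I'}$. This map is surjective. Its kernel $\mathfrak k$ is constant, since it depends only on $I$ and also only on $I'$. Hence $\ker d\psi=ds^{-1}(\mathfrak k)$, where $\mathfrak k$ has codimension $q$.

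Let $B$ be the abelian subvariety generated by the components of a general fiber of $\psi$. Then $\operatorname{Lie}B\subset\mathfrak k$. Put $A=\prod_a\Alb(U_a)/B$, so that $\dim A\geq q$. The induced sum map $Y\to A$ contracts these components, so its image has dimension at most $q$. Sums of copies of the image of $U_a$ grow in dimension until they become a translate of an abelian subvariety. Therefore $p$ copies of each type fill $A$, and $\dim A=q$.

The map $Y\to A$ is a sum of two surjective maps on complementary sets of factors. It is therefore smooth outside codimension $2$. By purity its Stein factorization is \'etale over $A$, and so is an abelian variety. Replacing $A$ by it makes the fibers connected. They are contracted by $\psi$, and this gives $\pi$.
\end{proof}

\section{Grafting rational curves}

\subsection{Completions of smooth spheres}

\begin{lemma}\label{graft}
Let $\sigma$ be a primitive family. Let $P$ be a compact connected manifold, possibly with boundary, and let $u:P\times\PP^1\to X^\sigma$ be a $C^\infty$ map.

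For every large $L$, one can assign to each $s\in P$ a non-empty set of \emph{completions} $(F;g_1,\dots,g_L)$. Here $g_j\in\sigma$, and $F$ is an unobstructed stable map with a marked point $\infty$ mapping to $u_s(\infty)$, at which evaluation is smooth. They have the following properties.
\begin{itemize}
\item[i)] Some of the $g_j$ are \emph{optional}. These are teeth of $F$, and $F$ remains unobstructed when they are removed. The completions at $s$ are obtained from one another by replacing optional teeth with arbitrary teeth of type $\sigma$.
\item[ii)] Each completion extends continuously to a neighborhood of $s$.
\item[iii)] If $u_s$ is holomorphic, then $F$ is $u_s$ with the teeth $g_1,\dots,g_L$ attached.
\item[iv)] The $2$-cycle $F-\sum g_j$ is homotopic to $u_s$, continuously in $s$.
\end{itemize}
In particular all the $F$ smooth to the same family.
\end{lemma}

\begin{proof}
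The last assertion follows from i), ii) and Lemma \ref{prim} iii).

\emph{Choices.} Choose a $C^\infty$ map $W(x,\xi)\in X$, defined for $x\in X$ and small $\xi\in\CC^m$, with $W(x,0)=x$. We require that $W$ be holomorphic in $\xi$, and that $\partial_\xi W$ have a right inverse $R$ which is also holomorphic in $\xi$. To get $W$, compose a split $C^\infty$ surjection $X\times\CC^m\to T_X$ with the local inverse of the orthogonal projection of $X$ to its embedded tangent space at $x$. Put $W_s(z,\xi)=W(u_s(z),\xi)$.

Cover the image of $u$ by finitely many open sets $O_a$ with holomorphic maps $S_{a,i}:O_a\times\PP^1\to X$, for $1\leq i\leq n$. We require that $S_{a,i}(y,\cdot)\in\sigma$, that $S_{a,i}(y,0)=y$, and that the vectors $v_{a,i}(y)=\partial_tS_{a,i}(y,0)$ form a frame. Very freeness makes this possible. Let $\rho_a$ be a partition of unity with compact supports in the $O_a$.

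In each of the discs $|z|<1$ and $|1/z|<1$, with its own coordinate, take the squares $Q$ of a grid of mesh $h$ with a vertex at the origin. Let $z_Q$ be the center of $Q$. Inside $Q$ choose disjoint discs of radius proportional to $h$, indexed by $j=(Q,a,i)$. Let $z_j$ be their centers. Let $\chi_j$ be rescalings of a fixed cut-off function, supported in these discs and equal to $1$ near $z_j$.

\emph{The equation.} Let $\xi$ lie in a small fixed ball of the H\"older space $C^{1/2}(\PP^1,\CC^m)$, and put $y(z)=W_s(z,\xi(z))$. Define numbers $\epsilon_j=O(h^2)$ by
\[
\sum_i\epsilon_{Q,a,i}\,v_{a,i}(y(z_Q))=\frac{h^2}{\pi}\,\rho_a(u_s(z_Q))\,(\partial_{\bar z}W_s)(z_Q,\xi(z_Q)).
\]
Put
\begin{equation}\label{ansatz}
f(z)=S_{a,i}\Big(y(z),\frac{\epsilon_j\chi_j(z)}{z-z_j}\Big)
\end{equation}
on the $j$-th disc when $\epsilon_j\neq0$, and put $f=y$ elsewhere. On the support of $\partial_{\bar z}\chi_j$ the second argument is $O(h)$, so $\partial_yS_{a,i}$ is invertible there. The map $f$ is holomorphic provided that $\bar\partial\xi=\mu[\xi]$, where
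\[
\mu[\xi]=-R\Big(\partial_{\bar z}W_s+\sum_j(\partial_yS_{a,i})^{-1}\partial_tS_{a,i}\,\frac{\epsilon_j\,\partial_{\bar z}\chi_j}{z-z_j}\Big)d\bar z.
\]

This form is bounded uniformly in $h$, $s$ and $\xi$. The integral of $\partial_{\bar z}\chi_j/(z-z_j)$ is $-\pi$, so the average of $\mu[\xi]$ over each square is $O(h^{1/2})$. The squares miss an area $O(h)$. Hence $\mu[\xi]\to0$ weakly as $h\to0$, uniformly in $s$ and $\xi$.

Let $T$ solve $\bar\partial$ on $\PP^1$, with value $0$ at $\infty$. It is compact from $L^q$ to $C^{1/2}$ for $q>4$, so $T\mu[\xi]\to0$ uniformly in norm. Since $T\mu[\xi]$ is holomorphic in $\xi$, Cauchy's estimate makes it a contraction on a smaller ball. For small $h$ and small $c\in\CC^m$, the equation $\xi=c+T\mu[\xi]$ therefore has a unique solution in that ball, continuous in $s$ and holomorphic in $c$.

We obtain holomorphic maps $f_{s,c}$, and we put $f_s=f_{s,0}$. If $u_s$ is holomorphic then $\mu[0]=0$, so $f_s=u_s$ and all $\epsilon_j$ vanish.

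\emph{Completions.} Call $j$ compulsory at $s$ if $u_s(z_Q)\in\operatorname{supp}\rho_a$. In that case put $g_j=S_{a,i}(y(z_j),\cdot)$, and attach $g_j$ to $f_s$ at $z_j$ if $\epsilon_j=0$. For every other $j$, attach an arbitrary optional tooth $g_j$ to $f_s$. Add further optional teeth to reach $L$ indices. This defines $F$.

Near a compulsory $z_j$, the stable map is $S_{a,i}(y(z),t)$ on the curve $t(z-z_j)=\epsilon_j$. This gives ii). Scaling $\xi$ and the $\epsilon_j$ to zero in \eqref{ansatz} gives iv).

It remains to check unobstructedness, with or without the optional teeth. Let $C$ be the domain. The dual of the obstruction space consists of the sections $\theta$ of $F^*\Omega_X\otimes\omega_C$ which map to zero in $\Omega_C\otimes\omega_C$. Such a section vanishes on each free tooth. It is therefore a section of $f_s^*\Omega_X\otimes\omega_{\PP^1}$. The torsion of $\Omega_C$ at each node shows that $\theta$ annihilates the tangent vector of the tooth there.

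The sections $\partial_cf_{s,c}$ of $f_s^*T_X$ have at most simple poles at the compulsory teeth, in exactly those directions. So $\theta(\partial_cf_{s,c})$ is a holomorphic $1$-form on $\PP^1$, and vanishes. These sections span $T_X$ at $\infty$. Hence $\theta=0$, and evaluation at $\infty$ is smooth.
\end{proof}

\begin{cor}\label{divide}
Let $\sigma$ be as in Lemma \ref{sigma}. Modulo $[\sigma]$, every element of $H_2(X,\ZZ)$ is the class of a primitive family. For every family $\tau$ there are a primitive family $\tau'$ and an integer $k$ with $\tau+\tau'=k\sigma$.
\end{cor}

\begin{proof}
The set $X^\sigma$ is simply connected, and $\pi_2(X^\sigma)=H_2(X,\ZZ)$. Lemma \ref{graft} for a point gives the first statement, after adding one copy of $\sigma$. The same lemma for an interval shows that two families of the same class become equal after adding a multiple of $\sigma$.

Choose a primitive $\tau''$ of class $-[\tau]$ modulo $[\sigma]$. Then $\tau+\tau''$ has the class of some $k\sigma$. Hence $\tau+\tau''+L\sigma=(k+L)\sigma$ for large $L$.
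\end{proof}

\subsection{Maps to abelian varieties}

Fix $\omega$ as in Lemma \ref{sigma}.

\begin{prop}\label{alb}
There is a finite set $\T$ of primitive families, containing $\omega$, with the following properties.
\begin{itemize}
\item[i)] For general $x$, the images of the groups $H_1(\tau_x,\ZZ)$, for $\tau\in\T$, generate $H_1(J,\ZZ)$.
\item[ii)] Let $\kappa$ be a sum of families which includes every member of $\T$. There is an $L$ such that, for general $x$, for fixed $h_i\in\omega_x$, and for every morphism $\alpha$ from $(\kappa+L\omega)_x$ to an abelian variety $A$, the map
\[
\beta:\kappa_x\to A,\qquad g\mapsto\alpha(g\vee h_1\vee\dots\vee h_L),
\]
generates an abelian subvariety of dimension at most $\dim J$.
\end{itemize}
\end{prop}

\begin{proof}
For fixed families and fixed $L$, the assertions are constructible conditions on $x$. We may therefore fix a very general $x$.

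A loop of based spheres gives an element of $\pi_1(\Omega^2X)=\pi_3(X)$. Its Hurewicz image in $H_3(X,\ZZ)$ represents the image of the loop under $\AJ$. The Hurewicz map is onto, and its kernel is generated by the composites $b\circ\eta$, where $b\in\pi_2(X)$ and $\eta$ is the Hopf map \cite{Wh}.

i) Represent a class in $H_3(X,\ZZ)$ by a loop $u_s$ of spheres based at $x$. Apply Lemma \ref{graft} with $\sigma=\omega$ and $P=S^1$. The possible optional teeth form a connected space, so completions can be chosen continuously around the loop. By iv), our class is a combination of the class of a loop in some $\ol\tau_x$, with $\tau$ primitive, and the classes of loops in $\omega$.

The evaluation map of $\omega$ is smooth and surjective, with connected general fiber, and $X$ is simply connected. So $H_1(\omega_x)\to H_1(\omega)$ is onto \cite[Lemma 1.5]{No}. Since $H_3(X,\ZZ)$ is finitely generated, i) follows.

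ii) By Corollary \ref{divide}, the classes of primitive families form a semigroup which spans $H_2(X,\QQ)$. They are thus Zariski dense in it. Since $b\circ\eta$ is quadratic in $b$, we may enlarge $\T$ so that the classes $[\tau]\circ\eta$, for $\tau\in\T$, span the kernel of the Hurewicz map over $\QQ$.

Rotating the smoothing parameter of a tooth of type $\tau$ gives a loop of parametrized curves in $\kappa_x$ of class $\pm[\tau]\circ\eta$. This loop bounds a disc in $\ol\kappa_x$, so $\beta$ kills it. Hence the kernel of $H_1(\kappa_x,\QQ)\to H_3(X,\QQ)$ is spanned by loops killed by $\beta$ and by finitely many loops which are null-homotopic in $\Omega^2X$. It suffices to show that $\beta$ kills the latter rationally.

Choose smooth null-homotopies $u$, with $P$ a disc. Choose $L$ so that Lemma \ref{graft} applies to all of them with $\sigma=\omega$ and $L-1$ teeth. Put $\kappa'=\kappa+(L-1)\omega$. By iii), all the completions lie in $\ol{\kappa'}_x$.

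The curves of $\kappa'_x$ dominate $X$. They do not lift to a cover, because they degenerate to curves with a general tooth of type $\omega$. As in Lemma \ref{prim} i), their evaluation map has irreducible general fiber $E_y$. On $E_y\times\omega_y$, the map $\alpha(F\cup g)$ is a sum of maps on the two factors.

Choose a multisection of the fibers $E_y$, of degree $e$. Let $\alpha''(g)$ be the sum of the values $\alpha(F\cup g)$ over its points. Then $e\alpha(F\cup g)-\alpha''(g)$ does not depend on $g\in\omega_y$. The attaching points move on rational curves, so
\[
e\,\alpha(F\cup g)=\alpha'(F)+\alpha''(g)
\]
for morphisms $\alpha':\ol{\kappa'}_x\to A$ and $\alpha'':\omega\to A$.

Apply this formula in two ways to a curve $F_0\cup g\cup g'$ with two teeth, where $F_0$ is unobstructed. It shows that $\alpha'(F_0\cup g)-\alpha''(g)$ is independent of the tooth $g$. Therefore
\[
\Psi(s)=\alpha'(F)-\sum_j\alpha''(g_j)
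\]
is independent of the completion at $s$, and it is continuous on the disc. On the boundary, $u_s$ is free and all the teeth may be replaced by the fixed petals $h_i$. So $\Psi(s)=e\beta(u_s)+\text{const}$ there. Thus $e\beta$ kills the boundary loop.
\end{proof}

\section{Quotients dominated by combs}

\subsection{Merging and splitting teeth}

Let $\Lambda\subset\ol M$ be a locus of combs with handle in a primitive family $M_0$, in which every type of tooth occurs at least $2p+2$ times. Suppose that $\Lambda$ dominates $Z$, where $\dim Z\leq p$.

For very general $f\in M_0$, let $Z_f$ be the closure of the image of the combs with handle $f$. It meets $Z^\circ$, so it is not uniruled. By Lemma \ref{prim} ii) and Proposition \ref{sym}, on these combs we have
\begin{equation}\label{sum}
\varphi=\pi\Big(\sum_{\text{teeth}}\alpha_\tau(z,g)\Big),
\end{equation}
where $\alpha_\tau:U(f,\tau)\to A$ and $\pi:A\dra Z_f$ is generically finite.

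The sum extends continuously when teeth collide, or when a tooth degenerates to a bouquet. By Lemma \ref{extend}, formula \eqref{sum} holds at such a limit whenever either side has a limiting value in $Z^\circ$.

We may \emph{merge} teeth, replacing a group of them by one tooth whose type contains the smoothings of a bouquet of the given types. We may also \emph{split} teeth, which is the reverse operation.

\begin{lemma}\label{merge}
Let $\Lambda'$ be obtained from $\Lambda$ by merging or splitting, leaving at least $p$ teeth of each type untouched. Then $\Lambda'$ dominates $Z$.
\end{lemma}

\begin{proof}
Attach the relevant bouquets and the untouched teeth to $f$. The result is a limit of combs with handle $f$ from each of the two loci. As the untouched teeth vary, the sum in \eqref{sum} ranges over a dense subset of $A$. So the image of the closure of $\Lambda'$ contains a dense subset of $Z_f$, for every very general $f$.
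\end{proof}

\subsection{Proof of Theorem \ref{combs}}

The number of teeth used below depends only on $M_0$, the $\tau_a$ and $p$. We choose $k_0$ so that all the operations are possible, and so that every type present occurs at least $2p+2$ times at each stage.

\emph{Step 1: preparing the teeth.} By merging we produce teeth of the type $\sigma$ of Lemma \ref{sigma}. By Corollary \ref{divide}, further merging and splitting produces teeth of any prescribed type. We produce the type $M_0$ and all the types in $\T$. Finally, for each non-primitive type $\tau$ now present, we produce the type $\tau+\sigma$. The resulting locus dominates $Z$, and we use \eqref{sum} for it.

\emph{Step 2: the primitive types generate $A$.} For a bouquet $b=g\vee g'$ at a point of $f$, with $g\in\tau$ and $g'\in\sigma$, put
\[
\delta(b)=\alpha_{\tau+\sigma}(b)-\alpha_\tau(g)-\alpha_\sigma(g').
\]
Consider a limit comb with two such bouquets $b_1$ and $b_2$. Either may be regarded as a degenerate tooth of type $\tau+\sigma$, and the other as two teeth which have collided. Hence $\pi(a+\delta(b_1))=\pi(a+\delta(b_2))$ for general $a\in A$. The map $\pi$ is generically finite and the bouquets form an irreducible space, so $\delta$ is constant.

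Thus $A$ is generated by the $\alpha_\tau$ with $\tau$ primitive. Moreover, for such a type and for general $x=f(z)$, the fiber $\tau_x$ generates the same subvariety as $U(f,\tau)$. Indeed, modulo the former subvariety, $\alpha_\tau$ factors through $\PP^1$. It follows that $p$ teeth of each primitive type dominate $A$, even when their attaching points are held fixed.

\emph{Step 3: $Z_f=Z$.} Let all the teeth collide at a general point of $f$, with image $x$. We obtain a bouquet with $f$ as one petal. Let $f'$ be another petal of type $M_0$, very general in $(M_0)_x$. Fix $f$, $f'$ and the non-primitive petals, and vary the others.

By Step 2, the image of these bouquets is dense in $Z_f$. They are also limits of combs with handle $f'$, so their image is dense in $Z_{f'}$. Hence $f\mapsto Z_f$ is constant on $(M_0)_x$. It descends to a rational map from $X$ to the Hilbert scheme of $Z$, which is constant on the general member of $M_0$. By Lemma \ref{prim} i) this map is constant. The $Z_f$ cover a dense subset of $Z$, so $Z_f=Z$.

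\emph{Step 4: $\dim Z\leq\dim J$.} Let $\kappa$ be the sum of the primitive types present, and take $L$ from Proposition \ref{alb} ii). Merge $2p+2$ groups of teeth into teeth of type $\kappa+L\omega$. Each group consists of one tooth of each primitive type and $L$ extra teeth of type $\omega$. Write $\varphi=\pi'(\sum\alpha')$ for formula \eqref{sum} on the new locus.

Consider the limit combs on which these groups are bouquets at fixed general points of $f$. In each bouquet vary the petals making up $\kappa$, and fix everything else. By Steps 2 and 3, the image in $Z$ is dense.

The map $\alpha'$ does not depend on the positions of the petals on the contracted curve, since these vary in a rational variety. By Proposition \ref{alb} ii), each bouquet therefore generates an abelian subvariety of dimension at most $\dim J$. This subvariety is the same at all general points of $f$, as abelian subvarieties are rigid. So $\sum\alpha'$ stays in one translate of it. Hence $\dim Z\leq\dim J$.

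\emph{Step 5: conclusion.} The composite $A\dra Z\dra J$ is a homomorphism up to translation. Its composite with each $\alpha_\tau$ is $\AJ$, again up to translation. By Proposition \ref{alb} i), it is surjective on integral $H_1$. Since $\dim A=\dim Z\leq\dim J$, it is an isomorphism. Therefore $Z\dra J$ is birational. \qed

\section{Breaking curves in a fiber}

In this section $X$ is Fano and satisfies \eqref{star}, and degree means anticanonical degree. Let $\varphi:M\dra Z$ be dominant, with $Z$ not uniruled and $\dim Z\leq p$.

\begin{prop}\label{break}
Let $\Lambda\subset\ol M$ be an irreducible component of a locus of combs with $l\geq0$ teeth and a handle of degree $d\geq10n(p+n+2)$. Suppose that $\Lambda$ dominates $Z$. Then so does a component of a locus of combs with teeth of the same $l$ types and one more tooth, of degree at most $20n$.
\end{prop}

We first find a degeneration of the handle with a bubble at a general point of $X$. The limit may be obstructed. We then cut off this bubble while leaving the rest of the curve smooth.

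\subsection{A bubble at a general point}

Put $k=\lfloor d/5n\rfloor$ and $m=3k$, so that $k>2(p+n)+2$. Let $T$ be the variety of combs in $\Lambda$ with a parametrization $f$ of the handle and $m$ further points $z_i\in\PP^1$. Let $\KK=\CC(T)$. Write $x_i=f(z_i)$, and let $w_1,\dots,w_l$ be the attaching points of the teeth.

\begin{lemma}\label{bubble}
There is a divisorial valuation of $\KK$, trivial on $\CC(Z)$ and on $\CC(z,w)$, with the following property. The limit of the handle consists of a parametrized component $f_0$ with trees attached. One of these trees has positive degree at most $20n$ and is attached at some $z_i$, where $f_0(z_i)$ is a generic point of $X$.
\end{lemma}

\begin{proof}
Assume first that the general handle is birational onto its image. Let $\KK_0\subset\KK$ be generated by $\CC(Z)$ and all the $z_i,x_i,w_j$.

Choose a general rational function $h$ on $X$. The bundle $f^*T_X$ has a summand of degree at least $d/n\geq m+k+p$. Its sections which vanish at all the $z_i$ have arbitrary derivatives at $k+p$ of these points. So $k+p$ of the functions $\lambda_i=1/(h\circ f)'(z_i)$ are algebraically independent over $\CC(z,x,w)$. After renumbering, $\lambda_1,\dots,\lambda_k$ are independent over $\KK_0$. Give $\KK_0(\lambda)$ the monomial valuation which is trivial on $\KK_0$ and has value $1$ on each $\lambda_i$.

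Let $c$ be the Chow point of $f$. Its locus over $\KK_0(\lambda)$ is a projective variety, of dimension $r$, say. The closure of this variety over the valuation ring has a special fiber of dimension $r$. Extend the valuation to a divisorial valuation of $\KK$ for which $c$ specializes to a generic point of that fiber.

The map $f$ is algebraic over $\CC(c,z,x)$, and the $w_j$ are independent over this field. Hence
\[
r\geq d+n+m-\td\CC(z,x)-p-k.
\]
If $c_0$ is the limit cycle, it follows that
\begin{equation}\label{lower}
\td\CC(c_0,z,x)\geq d+n+m-k-p.
\end{equation}

Now take the stable limit of the graph of $f$, with its $m$ marked points. The $z_i$ stay distinct, so each tree attached to $f_0$ contains at most one marked point. Let $q$ be the number of marked trees. For $i\leq k$ the derivative at $z_i$ becomes infinite, so there is a tree at $z_i$. Thus $q\geq k$. Put $y_i=f_0(z_i)$.

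Consider a tree of degree $\delta$ attached at $y$, and build its image one curve at a time. By \eqref{star}, the first curve has fewer moduli over $\CC(y)$ than its degree. Each later curve has at most as many moduli as its degree, counting the point of attachment. A free curve has one modulus fewer in either case.

A marked tree contains a free curve, since $x_i$ is generic. So its image and $x_i$ together have at most $\delta-1$ moduli over $\CC(y_i)$. An unmarked tree has at most $\delta$ moduli over the image of $f_0$.

Let $d_0=\deg f_0$, and let $e$ be the transcendence degree of the image of $f_0$ together with all the $z_i$ and $y_i$. The left side of \eqref{lower} is at most $e+(d-d_0)-q$. Therefore
\begin{equation}\label{count}
e\geq d_0+n+m+q-k-p.
\end{equation}

Suppose that $f_0$ lies in a proper subvariety of $X$ defined over $\CC$. Then $q=m$. If $f_0$ is constant, then $e\leq m+n$. Otherwise $f_0$ is an $a$-fold cover of a curve of degree $\delta$. This curve has at most $n+\delta-2$ moduli by \eqref{star}, so $f_0$ has at most $n+\delta+2a-1$. For $\delta\geq2$ we get $e\leq m+d_0+n+1$. For $\delta=1$ we may also count the $y_i$ directly as points on the curve, which gives
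\[
e\leq m+n+\min(2d_0,m)\leq m+n+d_0+m/2.
\]
Each case contradicts \eqref{count}, since $m=3k$ and $k>2p+2$.

So $f_0$ passes through a generic point. It is free or constant, and has at most $d_0+n$ moduli. If $y_i$ is not generic, then $z_i$ is algebraic over $\CC(f_0)$. If this happens for $b$ indices, then $e\leq d_0+n+m-b$, and \eqref{count} gives $b\leq p$. Hence at least $k-p\geq k/2$ marked trees are attached at generic points. One of them has degree at most $2d/k\leq20n$.

If the general handle is a multiple cover, then a dimension count shows that its image is a free curve of degree $2$, with $n-1$ moduli. Add these moduli to $\KK_0$, replace $p$ by $p+n$, and let $c$ be the stable map $f$ instead of its cycle. All non-constant components of the limit are now free. The bounds on the trees hold for the stable maps themselves, and $f_0$ has at most $d_0+n$ moduli. The same argument applies, with $f_0$ in place of its image in the definition of $e$.
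\end{proof}

\subsection{Proof of Proposition \ref{break}}

Realize the valuation by a divisor on a smooth model of $T$. At a very general point of this divisor choose coordinates $(t,\xi)$, in which the divisor is $t=0$. The map $\varphi$ is regular at this point, and its value $\zeta\in Z$ is very general.

Translate the coordinate on the handle so that $z_i=0$. Restrict $\xi$ to an $n$-dimensional ball on which $\xi\mapsto f_0(0,\xi)$ is an open embedding. In projective coordinates,
\[
f(z,t,\xi)=[\,z^aP(z,\xi)+tQ(z,t,\xi)\,],\qquad a\geq1,\quad P(0,0)\neq0.
\]
Put $t=r^{a+1}$ and $u=r/z$, so that $t/z^a=ru^a$. Choose $n$ affine coordinates which are local coordinates on $X$ at $f_0(0,0)$. For small $\rho$ they give a holomorphic map $\Phi(z,u,r,\xi)$ to $X$, defined for $|z|<2\rho$ and $|u|<2$, such that
\[
\Phi=f\ \text{ on }\ zu=r,\qquad\Phi(z,u,0,\xi)=f_0(z,\xi).
\]

We now replace the neck $zu=r$ by $zu=s$, with $s$ a new parameter. We look for bounded holomorphic functions $\xi_{\rm out}(z)$ on $|z|>\rho$ and $\xi_{\rm in}(u)$ on $|u|>1$, and for a function $A(z)+B(u)$ on the neck. We normalize them by $B(0)=0$ and $\xi_{\rm out}(\infty)=c$, where $c$ is a small constant. They must satisfy
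\begin{align*}
\Phi(z,r/z,r,\xi_{\rm out})&=\Phi\big(z,s/z,r,A(z)+B(s/z)\big)&&\text{for }\rho<|z|<2\rho,\\
\Phi(r/u,u,r,\xi_{\rm in})&=\Phi\big(s/u,u,r,A(s/u)+B(u)\big)&&\text{for }1<|u|<2.
\end{align*}
At $r=s=c=0$, after multiplying by the inverse of $\partial_\xi f_0$, the linearization is
\[
(\xi_{\rm out},A,B,\xi_{\rm in})\longmapsto(\xi_{\rm out}-A,\ \xi_{\rm in}-A(0)-B).
\]
This is an isomorphism, by Laurent decomposition. The implicit function theorem gives a unique small solution, holomorphic in $(r,s,c)$. For $s=r$ it is the constant $c$.

For $r\neq0$, the maps $f(z,t,\xi_{\rm out}(z))$, $\Phi$ and $f(r/u,t,\xi_{\rm in}(u))$ now glue to a map from a genus $0$ curve to $X$. The points $w_j$ stay away from $0$. We attach the old teeth at the solutions of $w=w_j(t,\xi_{\rm out}(w))$, using their parameters at $(t,\xi_{\rm out}(w))$.

For $s=r$ we recover the original combs. For $s=0$ we get a comb with one more tooth, whose degree is that of the tree in Lemma \ref{bubble}. The new tooth and the new handle are free, because varying $c$ moves their common point over an open subset of $X$.

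Set $c=0$. The teeth, their attaching points, and the values of the handle at fixed points are meromorphic in $(r,s)$. Hence so is $\varphi$. Along $s=r$ it tends to $\zeta\in Z^\circ$. By Lemma \ref{extend} it is holomorphic at the origin, so it also tends to $\zeta$ along $s=0$.

Thus $\zeta$ lies in the closure of the image of the graph of $\varphi$ over the new combs. As $\zeta$ is very general, some component of the new comb locus dominates $Z$. \qed

\subsection{Proof of Theorem \ref{main}}

It suffices to prove, for every $p$ and for $N$ large, that $Z\dra J$ is birational whenever $\AJ$ factors through $\varphi$. Part i) then follows by taking for $Z$ the Stein factorization of $\AJ$. Part ii) follows by replacing $Z$ with the image of $(\varphi,\AJ)$. Both varieties are non-uniruled, of dimension at most $p+\dim J$.

Suppose that the claim fails for a sequence $M_\nu\dra Z_\nu$ with $N\to\infty$. Apply Proposition \ref{break} repeatedly, starting with no teeth. Each $Z_\nu$ is dominated by a component $\Lambda_\nu$ of a locus of combs whose handle and teeth have bounded degree. There are finitely many families of bounded degree, so we may assume that the family of the handle is fixed. Let $f$ be a very general member of it.

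A component of the fiber of $\Lambda_\nu$ over $f$ is parametrized by a product of irreducible components of the spaces $U(f,\tau)$. Call these finitely many components \emph{kinds}. After passing to a subsequence, the number of teeth of each kind is either constant or tends to infinity. Let $M_0$ be the family obtained by smoothing $f$ together with all the teeth of the bounded kinds and one tooth of each unbounded kind.

We claim that $M_0$ is primitive. Otherwise it lifts to a cover $Y$, and so does the comb just described. The curve $f$ has finitely many lifts. So there is one lift of $f$ through which the general tooth of every kind that occurs also lifts. Then a comb in $\Lambda_\nu$, with general components, lifts to the \'etale locus of $Y\to X$. All nearby curves in $M_\nu$ lift too, which contradicts the primitivity of $M_\nu$.

The locus of combs with handle in $M_0$ and the remaining teeth contains $\Lambda_\nu$ in its closure, so it dominates $Z_\nu$. The types of these teeth together meet every prime divisor $D$, since otherwise $M_\nu\cdot D=M_0\cdot D$ would be bounded. Their multiplicities tend to infinity. For large $\nu$, Theorem \ref{combs} gives a contradiction. \qed

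\section{Particular cases and examples}\label{examples}

\noindent\textbf{Hypersurfaces.}
Condition \eqref{star} holds whenever the evaluation maps $\ol{\mathcal M}_{0,1}(X,\beta)\to X$ have fibers of the expected dimension. This is so for a general hypersurface of degree at most $m-2$ in $\PP^m$ \cite{RY,HRS2}. For $m\geq5$ we have $J=0$.

\begin{cor}
Let $X\subset\PP^m$ be a general hypersurface of degree at most $m-2$, with $m\geq5$, and fix $p$. A primitive family of large degree on $X$ is either rationally connected or has an MRC quotient of dimension greater than $p$.
\end{cor}

The second case occurs for very general cubic fourfolds \cite{dJS}.

\medskip
\noindent\textbf{Threefolds.}
Let $X$ be a Fano threefold of Picard number one, and call a curve of anticanonical degree $1$ a line.

A dominant component of the space of rational curves of degree $\delta$ has dimension $\delta$, and its general member avoids a given point. A non-dominant component sweeps out a surface covered by lines \cite[Theorem 1.1]{BLRT}. If this surface is not rational, the only rational curves which move on it are the lines. This gives \eqref{star} in the following cases.

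\begin{cor}
Theorem \ref{main} holds for every Fano threefold of Picard number one and index at least two. In index one, it holds if each point lies on finitely many lines and the lines cover no rational surface. The latter case includes the general quartic threefold.
\end{cor}

\noindent\textbf{Cubic threefolds.}
On a smooth cubic threefold there are two families of each degree $e\geq2$ in $\PP^4$ \cite{CS}. One consists of covers of straight lines. It maps onto the Fano surface, and its Abel--Jacobi map is not dominant. So primitivity cannot be omitted from Theorem \ref{main}.

The other family consists generically of smooth curves. It is primitive for large $e$, by Lemmas \ref{prim} and \ref{sigma}. For fixed $p$ and large $e$, every non-uniruled variety of dimension at most $p$ dominated by this family is therefore dominated by the $5$-dimensional intermediate Jacobian.

\medskip
\noindent\textbf{Moduli of bundles.}
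In genus $2$, the moduli space studied in \cite{C} is an intersection of two quadrics in $\PP^5$. It satisfies \eqref{star}, and Castravet's theorem shows that the first case of Corollary \ref{gap} occurs.

In genus at least $3$ the moduli space contains planes, and \eqref{star} fails. The MRC quotient of the main component is still $J$, by \cite{C}. So \eqref{star} is not necessary for the conclusion. By Theorem \ref{combs}, removing it from Theorem \ref{main} would require only a proof of Proposition \ref{break} without it.

\begin{thebibliography}{BDPP}

\bibitem[Be]{Be} D. Beraldo, \emph{Stability for holomorphic spheres in rationally connected varieties}, arXiv:2612.51002.

\bibitem[BLRT]{BLRT} R. Beheshti, B. Lehmann, E. Riedl, S. Tanimoto, \emph{Moduli spaces of rational curves on Fano threefolds}, Adv. Math. \textbf{408} (2022).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

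\bibitem[C]{C} A.-M. Castravet, \emph{Rational families of vector bundles on curves, I and II}, preprints (2003).

\bibitem[CS]{CS} I. Coskun, J. Starr, \emph{Rational curves on smooth cubic hypersurfaces}, Int. Math. Res. Not. (2009), 4626--4641.

\bibitem[dJS]{dJS} A. J. de Jong, J. Starr, \emph{Cubic fourfolds and spaces of rational curves}, Illinois J. Math. \textbf{48} (2004), 415--450.

\bibitem[DGX]{DGX} Y.-H. Du, B. Guo, S.-Y. Xie, \emph{Algebraic approximation and Oka maps for rationally connected fibrations}, arXiv:2609.11883.

\bibitem[Go]{Go} A. Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. \textbf{22} (2012), 311--351.

\bibitem[GHS]{GHS} T. Graber, J. Harris, J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[HRS1]{HRS1} J. Harris, M. Roth, J. Starr, \emph{Abel--Jacobi maps associated to smooth cubic threefolds}, arXiv:math/0202080.

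\bibitem[HRS2]{HRS2} J. Harris, M. Roth, J. Starr, \emph{Rational curves on hypersurfaces of low degree}, J. Reine Angew. Math. \textbf{571} (2004), 73--106.

\bibitem[HW]{HW} W. Hu, P. Wu, \emph{One-cycles on rationally connected varieties}, arXiv:2612.01264.

\bibitem[K]{K} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer-Verlag (1996).

\bibitem[Lin]{Lin} H.-Y. Lin, \emph{Rational maps from punctual Hilbert schemes of K3 surfaces}, arXiv:1311.0743.

\bibitem[No]{No} M. V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983), 305--344.

\bibitem[RY]{RY} E. Riedl, D. Yang, \emph{Kontsevich spaces of rational curves on Fano hypersurfaces}, J. Reine Angew. Math. \textbf{748} (2019), 207--225.

\bibitem[Wh]{Wh} J. H. C. Whitehead, \emph{A certain exact sequence}, Ann. of Math. \textbf{52} (1950), 51--110.

\end{thebibliography}
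\end{document}
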